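\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pf}{{\bf Proof}.}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{example}{Example}
\newtheorem{prob}{Problem}

\begin{document}
\title{Bounded projections and matrix algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the range of a bounded projection on $B(\ell^2)$. We show that either $X$ is isomorphic to $B(\ell^2)$, or the norm of every matrix over $X$ is dominated by the row and column norms of its entries. The second alternative holds precisely when $X^*$ has Pisier's property $(\alpha)$. If the projection is completely bounded, the isomorphism is complete. The underlying result is local and holds in every $C^*$-algebra: the square of the best constant in the inequality is proportional to the size of the largest matrix algebra which is well complemented in $X$. It thus plays the role that the rank of a Cartan factor plays for contractive projections. In particular, a well complemented $d$-dimensional subspace of $M_N$ contains a well complemented copy of $M_r$ with $r$ of order $d/N$, and this order is best possible.
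\end{abstract}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

The range of a contractive projection on a $C^*$-algebra is isometric to a Jordan triple system, by a theorem of Friedman and Russo \cite{FR}. This algebraic structure makes classification possible. Neal and Russo \cite{NR} proved that an atomic contractively complemented subspace of $B(H)$ is completely semi-isometric to a sum of Cartan factors and of certain Hilbertian spaces $H_n^k$, which also occur in the work of Arazy and Friedman \cite{AF}. The size of the matrix algebras in such a space can be read off from the ranks of its summands.

When the ranks are unbounded one expects to find $B(H)$ itself. Christensen and Sinclair \cite{CS} proved that an injective von Neumann algebra with separable predual is completely isomorphic to $B(\ell^2)$ unless it is of type I and of bounded degree. Robertson and Wassermann \cite{RW} and Robertson and Youngson \cite{RY} obtained theorems of the same kind for injective operator systems and operator spaces. All of these results concern projections of norm one.

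For projections of larger norm there is no triple product. Already in the commutative case their ranges can be far from the classical spaces, as Acuaviva \cite{Ac} has recently shown for $L^1$. Questions about such ranges in spaces of operators were raised by Arazy and Lindenstrauss \cite{AL}, by Rosenthal \cite[section 4]{Ros}, and by Oikhberg and Rosenthal \cite[section 3]{OR}. Two general facts are known at the ends of the scale. Pisier \cite{P92} proved that a reflexive complemented subspace of a $C^*$-algebra is isomorphic to a Hilbert space. Blower \cite{Bl} proved that if $B(\ell^2)=X\oplus Y$, then one of $X,Y$ is isomorphic to $B(\ell^2)$. The latter theorem does not say which one.

In this paper we give a criterion. We attach to an operator space $X$ a number $\rho(X)$, defined by a single inequality. Theorem~\ref{thm:1} shows that for the range of any bounded projection on any $C^*$-algebra, $\rho(X)$ is proportional to the size of the largest well complemented matrix algebra in $X$. Theorems~\ref{thm:2} and~\ref{thm:3} give the resulting dichotomy, which characterizes $B(\ell^2)$ among its complemented subspaces, both as a Banach space and as an operator space. Gordon and Lewis \cite{GL} and Pisier \cite{P78} showed that matrix algebras obstruct unconditional structure. Theorem~\ref{thm:2} says that, for the duals of these ranges, they are the only obstruction to property $(\alpha)$.

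Theorem~\ref{thm:4} bounds $\rho(X)$ from below by a count of dimensions. It is a matrix counterpart of Bourgain's theorem \cite{Bo} that a finite dimensional $P_\lambda$-space contains $\ell^\infty_r$ with $r$ proportional to its dimension. For ranges of idempotent Schur multipliers there is a related combinatorial theorem of Balla, Hambardzumyan and Tomon \cite{BHT}.

Our main tool is the Khintchine inequality for chaos of degree two of Haagerup and Pisier \cite{HP}. The truncation of Gaussian sums in section 3 is in the spirit of \cite{HM}. The use of a random compression to extract a matrix algebra was suggested by entanglement distillation \cite{DW}. Section 4 is modeled on restricted invertibility \cite{BT}. Section 5 is a gliding hump argument, of the kind used in \cite{Bl} and, for noncommutative $L^p$-spaces, in \cite{RX}.

We do not classify the spaces on the small side of the dichotomy. In particular we do not settle Rosenthal's conjecture on the complete separable extension property, although Corollary~\ref{cor:csep} is a step toward it. The problems that remain are stated in section 6.

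\section{Preliminaries}

An {\it operator space} is a closed subspace $X$ of some $B(H)$. For a linear map $T$ we write $T_k[x_{ij}]=[Tx_{ij}]$ and $\|T\|_{cb}=\sup_k\|T_k\|$. We use two standard facts from \cite{Pa}. A map $T$ into $M_n$ satisfies $\|T\|_{cb}\le n\|T\|$. A complete contraction on $M_n$ has the form $b\mapsto\sum a_lbb_l$ with $\sum a_la_l^*\le1$ and $\sum b_l^*b_l\le 1$.

As in \cite{OR,NR}, $X\subset B(H)$ is {\it mixed injective} if it is the range of a bounded projection on $B(H)$. It is {\it injective} if the projection can be taken completely bounded. A separable $X$ has the {\it complete separable extension property} (CSEP) if completely bounded maps into $X$ extend completely boundedly from subspaces of separable operator spaces \cite{Ros}.

We put $K_0=(\oplus_n M_n)_{c_0}$. We denote by $\theta$ the transposition on $B(H)$ with respect to a fixed orthonormal basis. The letter $C$ stands for absolute constants, which may change from line to line.

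For a $C^*$-algebra $A$ and $x=[x_{ij}]\in M_k(A)$, let $x^t=[x_{ji}]$ and
\[
\|x\|_R=\Big\|\sum_{i,j}x_{ij}x_{ij}^*\Big\|^{1/2},\qquad
\|x\|_C=\Big\|\sum_{i,j}x_{ij}^*x_{ij}\Big\|^{1/2},
\]
\[
\|x\|_{RC}=\max(\|x\|_R,\|x\|_C),\qquad
N(x)=\max(\|x\|,\|x^t\|,\|x\|_{RC}).
\]
Thus $\|x\|_R$ and $\|x\|_C$ are the norms obtained by placing all $k^2$ entries in one row or in one column. They depend only on the operator space structure.

\begin{defn}
The {\rm matrix rank} of a non-zero operator space $X$ is the least $\rho=\rho(X)\in[1,\infty]$ such that
\[
\|x\|^2\le\rho\,\|x\|_{RC}^2\qquad\mbox{for all $k$ and all }x\in M_k(X).
\]
\end{defn}

Since $\|x^t\|_{RC}=\|x\|_{RC}$, we have
\begin{equation}\label{eq:N}
N(x)\le\rho(X)^{1/2}\|x\|_{RC}\qquad(x\in M_k(X)).
\end{equation}

\begin{lem}\label{lem:elem}
Let $x,y\in M_k(B(H))$.
\begin{description}
\item[(a)] $\|xy\|_C\le\|x\|\,\|y\|_C$, $\|xy\|_R\le\|x\|_R\|y\|$, and $\|(xy)^t\|\le\|x\|_R\|y\|_C$.
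\item[(b)] If $\xi\in\CC^k\otimes H$ has Schmidt rank at most $s$, then $\|x\xi\|\le\sqrt s\,\|x\|_C\|\xi\|$.
\end{description}
\end{lem}
\pf\
The first two inequalities in (a) are obtained column by column and row by row. For the third, apply the Cauchy--Schwarz inequality to
\[
\langle(xy)^t\xi,\eta\rangle=\sum_{i,j,l}\langle y_{li}\xi_j,x_{jl}^*\eta_i\rangle .
\]
For unit vectors $f\in\CC^k$ and $\zeta\in H$ we have $\|x(f\otimes\zeta)\|^2\le\sum_{i,j}\|x_{ij}\zeta\|^2\le\|x\|_C^2$. Summing over the Schmidt decomposition of $\xi$ gives (b).
\qed

\medskip

Let $\varepsilon_i,\varepsilon_j'$ be independent random signs. For a matrix $F=[F_{ij}]$ over $A^*$, put $N^*(F)=\sup\{|\sum F_{ij}(x_{ij})|:N(x)\le1\}$. The next lemma collects the results of \cite{HP} for chaos of degrees one and two; see also \cite[section 9.8]{P03}. Degree one goes back to Pisier's noncommutative Grothendieck inequality and to \cite{LP}.

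\begin{lem}\label{lem:HP}
There is an absolute constant $K\ge1$ such that the following hold for all $C^*$-algebras $A$ and $B$.
\begin{description}
\item[(a)] $K^{-1}N^*(F)\le\EE\|\sum\varepsilon_i\varepsilon_j'F_{ij}\|\le KN^*(F)$ for every matrix $F$ over $A^*$.
\item[(b)] If $T:A\to B$ is bounded and $x\in M_k(A)$, then
\[
\|T_kx\|_{RC}\le K\|T\|\,\|x\|_{RC}\quad\mbox{and}\quad N(T_kx)\le K\|T\|N(x).
\]
\end{description}
\end{lem}

A Banach space has {\it property $(\alpha)$} \cite{P78} if there is a constant $L$ such that
\[
\EE\Big\|\sum s_{ij}\varepsilon_i\varepsilon_j'f_{ij}\Big\|\le L\,\EE\Big\|\sum\varepsilon_i\varepsilon_j'f_{ij}\Big\|
\]
for all finite matrices $[f_{ij}]$ over the space and all signs $s_{ij}$. Finally, we measure how well $M_r$ is complemented in $X$ by
\[
\gamma_r(X)=\inf\{\|u\|\,\|v\|:\ u:M_r\to X,\ v:X\to M_r,\ vu=\id\},
\]
with $\inf\emptyset=\infty$. We define $\gamma_r^{cb}(X)$ in the same way, using completely bounded norms.

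\section{Main Results and Reduction}

We state four theorems and reduce the first three to Propositions~\ref{prop:pair}, \ref{prop:inv} and~\ref{prop:sum}. All projections are assumed to be non-zero.

\begin{thm}\label{thm:1}
For each $\lambda\ge1$ there is a constant $C_\lambda$ with the following properties. Let $X$ be the range of a projection $P$ on a $C^*$-algebra, with $\|P\|\le\lambda$, and let $r\ge1$ be an integer.
\begin{description}
\item[(a)] If $r\le\rho(X)/C_\lambda$, then $\gamma_r(X)\le C_\lambda$.
\item[(b)] If $r\le\rho(X)/C_\lambda$ and $\|P\|_{cb}\le\lambda$, then $\gamma_r^{cb}(X)\le C_\lambda$.
\item[(c)] In all cases, $r\le C_\lambda\,\rho(X)\,\gamma_r(X)^2$.
\end{description}
\end{thm}

\begin{thm}\label{thm:2}
For the range $X$ of a bounded projection on a $C^*$-algebra, the following are equivalent.
\begin{description}
\item[(i)] $\rho(X)<\infty$.
\item[(ii)] $X^*$ has property $(\alpha)$.
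\item[(iii)] $\sup_r\gamma_r(X)=\infty$.
\item[(iv)] $\inf_r\gamma_r(X)/\sqrt r>0$.
\end{description}
\end{thm}

\begin{thm}\label{thm:3}
Let $X$ be the range of a bounded projection $P$ on a $C^*$-algebra $A$, and suppose that the conditions of Theorem~\ref{thm:2} fail.
\begin{description}
\item[(a)] If $A$ is a von Neumann algebra, then $X$ has a complemented subspace isomorphic to $B(\ell^2)$. If $A=B(\ell^2)$, then $X$ is isomorphic to $B(\ell^2)$.
\item[(b)] If $X$ is separable, then $X$ has a complemented subspace isomorphic to $K_0$. If $A=K_0$, then $X$ is isomorphic to $K_0$.
\end{description}
If $P$ is completely bounded, then these subspaces are completely complemented and these isomorphisms are complete.
\end{thm}

\begin{thm}\label{thm:4}
Every subspace $X$ of $M_N$ of dimension $d\ge1$ satisfies $\rho(X)\ge d/(4N)$. Consequently, if $X$ is the range of a projection of norm at most $\lambda$, then $\gamma_r(X)\le C_\lambda$ whenever $1\le r\le d/(4C_\lambda N)$. The same holds with completely bounded norms.
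\end{thm}

Since $\gamma_r(B(\ell^2))=1$ for all $r$, Theorems~\ref{thm:2} and~\ref{thm:3} yield the following.

\begin{cor}\label{cor:BH}
A mixed injective space $X\subset B(\ell^2)$ is isomorphic to $B(\ell^2)$ if and only if $X^*$ fails property $(\alpha)$. An injective space $X\subset B(\ell^2)$ which is Banach isomorphic to $B(\ell^2)$ is completely isomorphic to it.
\end{cor}

\begin{cor}\label{cor:csep}
If $X\ne0$ has the CSEP, then $X$ satisfies the conditions of Theorem~\ref{thm:2}.
\end{cor}
\pf\
The space $X$ is completely complemented in the separable $C^*$-algebra it generates. The CSEP passes to completely complemented subspaces, and $K_0$ fails it by a theorem of Kirchberg (see \cite{OR}). Now apply Theorem~\ref{thm:3}(b).
\qed

\medskip

We turn to the reduction. The normalized trace of a linear map $S:M_n\to M_n$ is
\[
\tau(S)=n^{-2}\sum_{p,q=1}^nS(e_{pq})_{pq}.
\]

\begin{defn}
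Let $T:A\to B(H)$ be bounded. An {\rm $n$-pair} $(\varphi,\psi)$ consists of a complete contraction $\psi:B(H)\to M_n$ and a map $\varphi:M_n\to A$ given in the form
\[
\varphi(a)=Y(a\otimes1_k)W,\qquad Y\in M_{1,nk}(A),\quad W\in M_{nk,1}(A),
\]
whose {\rm weight} $w(\varphi)=YY^*+W^*W$ is at most $1$. The {\rm value} of the pair for $T$ is $|\tau(\psi T\varphi)|$.
\end{defn}

Note that $\varphi$ is a complete contraction. Given isometries $U,V:\CC^r\to\CC^n$, we obtain an $r$-pair $(\varphi(U\cdot V^*),\,U^*\psi(\cdot)V)$ whose weight is at most $w(\varphi)$. We call it a {\it compression} of $(\varphi,\psi)$. Compression replaces $S=\psi T\varphi$ by
\[
S_{U,V}(a)=U^*S(UaV^*)V\qquad(a\in M_r).
\]

\begin{prop}\label{prop:pair}
For each $\lambda\ge1$ there are $\kappa>0$ and $n_0$ with the following property. Let $T:A\to B(H)$ satisfy $\|T\|\le\lambda$, and let $n\ge n_0$. Suppose that some $x\in M_k(A)$ satisfies
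\[
N(x)\le1,\qquad\|x\|_{RC}^2\le1/n,\qquad\|T_kx\|\ge1 .
\]
Then $T$ or $\theta T$ has an $n$-pair of value at least $\kappa$. If $\|T\|_{cb}\le\lambda$, then $T$ has one.
\end{prop}

\begin{prop}\label{prop:inv}
There is an absolute constant $C_0$ such that for every linear $S:M_n\to M_n$ and $r\le n$ there are isometries $U,V:\CC^r\to\CC^n$ with
\[
\|S_{U,V}-\tau(S)\id\|\le C_0\sqrt{r/n}\,\|S\| .
\]
The same statement holds with completely bounded norms on both sides.
\end{prop}

\begin{prop}\label{prop:sum}
Let $\kappa>0$, and suppose that the bounded map $T:A\to B(H)$ has $n$-pairs of value at least $\kappa$ for infinitely many $n$. Assume one of the following:
\begin{description}
\item[(a)] $A$ is a von Neumann algebra, and $\MM=(\oplus_nM_n)_{\ell^\infty}$.
\item[(b)] $T(A)$ is separable, and $\MM=K_0$.
\end{description}
Then there are completely bounded maps $J:\MM\to A$ and $Q:T(A)\to\MM$ with $QTJ=\id$.
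\end{prop}

{\bf Proof of Theorem~\ref{thm:1}.}
Regard $P$ as a map from the $C^*$-algebra $A\subset B(H)$ into $B(H)$. Suppose that $n_0\le n<\rho(X)$, and choose $x\in M_k(X)$ with $\|x\|^2>n\|x\|_{RC}^2$. After exchanging $x$ with $x^t$ if necessary and normalizing, we have $\|x^t\|\le\|x\|=1$. Since $P_kx=x$, Proposition~\ref{prop:pair} gives an $n$-pair $(\varphi,\psi)$ of value at least $\kappa$ for $P$ or for $\theta P$. Let $\psi'$ be $\psi$ or $\psi\theta$ accordingly, and put $S=\psi'P\varphi$. Then $\|S\|\le\lambda$ and $|\tau(S)|\ge\kappa$.

Fix an integer $m\ge\max(n_0,(2C_0\lambda/\kappa)^2)$ and take $C_\lambda>m$. If $r\le\rho(X)/C_\lambda$, we may use $n=mr$ above. Proposition~\ref{prop:inv} gives $U,V$ with $\|S_{U,V}-\tau(S)\id\|\le\kappa/2$, so that $\|S_{U,V}^{-1}\|\le2/\kappa$. The maps
\[
u(a)=P\varphi(UaV^*),\qquad v(z)=S_{U,V}^{-1}(U^*\psi'(z)V)
\]
satisfy $vu=\id$ and $\|u\|\,\|v\|\le2\lambda/\kappa$. This proves (a). If $\|P\|_{cb}\le\lambda$, we may take $\psi'=\psi$ and use completely bounded norms throughout, which proves (b).

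For (c), let $u:M_r\to X$ and $v:X\to M_r$ satisfy $vu=\id$. The matrix $e=[e_{ij}]\in M_r(M_r)$ has $\|e\|=r$ and $\|e\|_{RC}=\sqrt r$. Put $x=u_re$. By Lemma~\ref{lem:HP}(b) and (\ref{eq:N}),
\[
r=\|(vP)_rx\|\le K\lambda\|v\|\,\rho(X)^{1/2}\|x\|_{RC}\le K^2\lambda\|u\|\,\|v\|\,\rho(X)^{1/2}\sqrt r .\qed
\]

\medskip

{\bf Proof of Theorem~\ref{thm:2}.}
Theorem~\ref{thm:1} gives (i)$\Rightarrow$(iv)$\Rightarrow$(iii)$\Rightarrow$(i).

Assume (i), and let $P$ be the projection. For a matrix $f$ over $X^*$, put $F_{ij}=f_{ij}\circ P$ and
\[
m(f)=\sup\Big\{\Big|\sum f_{ij}(z_{ij})\Big|:z\in M_k(X),\ \|z\|_{RC}\le1\Big\}.
\]
By (\ref{eq:N}) and Lemma~\ref{lem:HP}(b),
\[
\rho(X)^{-1/2}m(f)\le N^*(F)\le K\|P\|\,m(f).
\]
Composition with $P$ embeds $X^*$ isomorphically in $A^*$. So by Lemma~\ref{lem:HP}(a), $\EE\|\sum\varepsilon_i\varepsilon_j'f_{ij}\|$ is equivalent to $m(f)$, with constants independent of $f$ and $k$. Changing the signs of the entries of $f$ does not change $m(f)$, and (ii) follows.

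If (iii) fails, then the trace classes $M_r^*$ embed uniformly in $X^*$. In $M_r^*$ the rank one matrix $[\varepsilon_i\varepsilon_j']$ has norm $r$. If $[s_{ij}]$ is a Hadamard matrix of order $r$, then $[s_{ij}\varepsilon_i\varepsilon_j']$ has norm $r^{3/2}$. Hence (ii) fails.
\qed

\medskip

{\bf Proof of Theorem~\ref{thm:3}.}
Since $\rho(X)=\infty$, the first paragraph of the proof of Theorem~\ref{thm:1} applies to every $n\ge n_0$. So Proposition~\ref{prop:sum} applies to $T=P$ or to $T=\theta P$. It applies to $T=P$ when $P$ is completely bounded. Thus the identity of $\MM$ factors through $X$, by means of $PJ$ and of $Q$ or $Q\theta$. In case (a), $\MM$ is completely isomorphic to $B(\ell^2)$ by \cite{CS}.

If $A$ is $B(\ell^2)$ or $K_0$, then $X$ is in turn isomorphic to a complemented subspace of $\MM$. The $\ell^\infty$-sum, respectively $c_0$-sum, of countably many copies of $\MM$ is completely isometric to a completely complemented subspace of $\MM$. Pe{\l}czy\'nski's decomposition method therefore shows that $X$ is isomorphic to $\MM$, and completely so if $P$ is completely bounded.
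\qed

\medskip

The three propositions are proved in sections 3, 4 and 5, and Theorem~\ref{thm:4} in section 6.

\section{Gaussian compressions}

In this section we prove Proposition~\ref{prop:pair}. Let $g_1,\dots,g_n,h_1,\dots,h_n$ be independent standard complex Gaussian columns in $\CC^k$, so that $\EE\,h_qh_q^*=1_k$. Their coordinates are written $g_{pi}$ and $h_{qj}$. For $\xi=(\xi_j)\in H^k$ we write $h^*\xi=\sum_j\bar h_j\xi_j\in H$. Then $\EE\|h_q^*\xi\|^2=\|\xi\|^2$.

The natural candidate for $\varphi$ is $e_{pq}\mapsto g_p^*xh_q$. Its norm need not be under control, so we truncate it, one side at a time.

\begin{lem}\label{lem:trunc}
Let $0<\delta\le1$, and let $x\in M_k(A)$ satisfy $\|x\|\le1$ and $\|x\|_C^2\le1/n$. There are columns $W_1,\dots,W_n\in M_{k,1}(A)$, depending continuously on $h_1,\dots,h_n$, and a matrix $\tilde x\in M_k(A)$, such that
\[
\sum_qW_q^*W_q\le\delta^{-4},\qquad\EE\,W_qh_q^*=\tilde x\quad(1\le q\le n),
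\]
\[
\|\tilde x\|\le1,\qquad\|\tilde x\|_C^2\le1/n,\qquad\|x-\tilde x\|\le2\delta^2 .
\]
\end{lem}
\pf\
Represent $A$ faithfully on a Hilbert space, and put
\[
G=\sum_q(xh_q)^*(xh_q),\qquad D=(1+\delta^4G)^{-1/2},\qquad W_q=xh_qD .
\]
Then $\sum W_q^*W_q=DGD$ is dominated both by $\delta^{-4}$ and by $G$. Also $\EE G=n\sum x_{ij}^*x_{ij}\le1$. By symmetry, $\tilde x=\EE\,W_qh_q^*$ does not depend on $q$. For a unit vector $\zeta$, Bessel's inequality gives
\[
\sum_{i,j}\|\tilde x_{ij}\zeta\|^2\le\EE\|W_1\zeta\|^2=n^{-1}\EE\langle DGD\zeta,\zeta\rangle\le1/n .
\]

Write $h=h_1$. For unit vectors $\xi=(\xi_j)$ and $\eta=(\eta_i)$ we have
\[
\langle\tilde x\xi,\eta\rangle=\EE\langle Dh^*\xi,h^*x^*\eta\rangle,\qquad
\langle x\xi,\eta\rangle=\EE\langle h^*\xi,h^*x^*\eta\rangle .
\]
Hence $\|\tilde x\|\le1$. Since $(1-D)^2\le\delta^4G$, we also get
\[
\|(x-\tilde x)\xi\|^2\le\EE\|(1-D)h^*\xi\|^2\le\delta^4\sum_q\EE\|(xh_q)(h^*\xi)\|^2 .
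\]
By independence, each term with $q\ne1$ is at most $1/n$. By the formula for Gaussian fourth moments, the term with $q=1$ equals
\[
\|x\xi\|^2+\sum_{i,j,l}\|x_{ij}\xi_l\|^2\le1+1/n .
\]
So the sum is at most $2$, and the last assertion follows.
\qed

\begin{lem}\label{lem:two}
Let $0<\delta\le1$ and $n\ge\delta^{-4}$. Let $x\in M_k(A)$ satisfy $\|x\|\le1$ and $\|x\|_{RC}^2\le1/n$. There are a matrix $x'\in M_k(A)$ and a random map $\varphi(a)=Y(a\otimes1_k)W$ from $M_n$ to $A$, with $YY^*+W^*W\le\delta^{-5}$, such that
\begin{equation}\label{eq:coef}
\EE\big[g_{pi}\bar h_{qj}\,\varphi(e_{pq})\big]=x'_{ij}\qquad\mbox{for all }p,q,i,j,
\end{equation}
and
\begin{equation}\label{eq:xprime}
\|x-x'\|\le3\delta,\qquad\|(x')^t\|\le\delta,\qquad\|x'\|_{RC}\le\frac1{2\delta\sqrt n}\le\delta .
\end{equation}
\end{lem}
\pf\
Apply Lemma~\ref{lem:trunc} to $x$ and the $h_q$, obtaining $W_q$ and $\tilde x$. Apply it also to $x^*$ and the $g_p$, obtaining $V_p$ and $\tilde y$. The matrix $b=x^*(\delta^2+xx^*)^{-1}$ satisfies
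\[
\|b\|\le1/(2\delta),\qquad\|x-xbx\|\le\delta/2 .
\]
Define
\[
\varphi(e_{pq})=V_p^*bW_q,\qquad x'=\tilde y^*b\tilde x .
\]
Then $\varphi$ has the required form, where $Y$ is the row with blocks $(2\delta)^{-1/2}V_p^*$ and $W$ is the column with blocks $(2\delta)^{1/2}bW_q$. Each of $YY^*$ and $W^*W$ is at most $\delta^{-5}/2$. Equation (\ref{eq:coef}) follows from the independence of the $g_p$ from the $h_q$.

Next,
\[
\|x'-xbx\|\le\|b\|\,(\|\tilde y^*-x\|+\|\tilde x-x\|)\le2\delta ,
\]
which gives the first estimate in (\ref{eq:xprime}). By Lemma~\ref{lem:elem}(a),
\[
\|x'\|_C\le\|b\|\,\|\tilde x\|_C,\qquad
\|x'\|_R\le\|b\|\,\|\tilde y\|_C,\qquad
\|(x')^t\|\le\|b\|\,\|\tilde y\|_C\|\tilde x\|_C .
\]
These give the other two.
\qed

\medskip

{\bf Proof of Proposition~\ref{prop:pair}.}
Put $\delta=1/(8K\lambda)$, and let $n\ge n_0\ge\delta^{-4}$. Apply Lemma~\ref{lem:two} to $x$ and to $x^t$, and call the resulting matrices $x'$ and $x''$. By (\ref{eq:xprime}), the remainder $z=x-x'-(x'')^t$ satisfies $N(z)\le4\delta$. Lemma~\ref{lem:HP}(b) gives $\|T_kz\|\le1/2$. Therefore
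\[
\|T_kx'\|\ge1/4\qquad\mbox{or}\qquad\|(\theta T)_kx''\|=\|T_k((x'')^t)\|\ge1/4 .
\]
If $\|T\|_{cb}\le\lambda$, the first inequality holds, because $\|T_k(x-x')\|\le3\lambda\delta\le3/8$. We treat the first case. The second is identical, with $\theta T$ and $x''$ in place of $T$ and $x'$.

Let $\varphi$ be the random map belonging to $x'$, and put $y=T_kx'$. By (\ref{eq:xprime}) and Lemma~\ref{lem:HP}(b),
\[
\|y\|_{RC}\le L/\sqrt n,\qquad\mbox{where }L=K\lambda/(2\delta)\ge1 .
\]
Choose unit vectors $\xi_0,\eta_0\in\CC^k\otimes H$ with $|\langle y\xi_0,\eta_0\rangle|\ge1/5$. From their Schmidt decompositions delete the terms whose coefficients exceed $20L/\sqrt n$, and call what remains $\xi$ and $\eta$. At most $n/(20L)^2$ terms are deleted from each vector. So Lemma~\ref{lem:elem}(b) bounds both $\|y(\xi_0-\xi)\|$ and $\|y^*(\eta_0-\eta)\|$ by $1/20$. Hence
\[
|\langle y\xi,\eta\rangle|\ge1/10 .
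\]

Define random operators $F,G:\CC^n\to H$ by $Fe_q=h_q^*\xi$ and $Ge_p=g_p^*\eta$, and put $\psi(b)=G^*bF$. By (\ref{eq:coef}),
\[
\EE\,\tau(\psi T\varphi)
=n^{-2}\sum_{p,q}\sum_{i,j}\EE\big[g_{pi}\bar h_{qj}\langle T\varphi(e_{pq})\xi_j,\eta_i\rangle\big]
=\langle y\xi,\eta\rangle .
\]

The operator $F$ is a standard Gaussian $k\times n$ matrix followed by the operator $\Lambda:e_j\mapsto\xi_j$. The singular values of $\Lambda$ are the Schmidt coefficients of $\xi$. So its Hilbert--Schmidt norm $\|\Lambda\|_2$ is at most $1$, and $\|\Lambda\|\le20L/\sqrt n$. Chevet's inequality and the equivalence of Gaussian moments \cite[Chapter 3]{LT} give
\[
\EE\|F\|^2\le C(\|\Lambda\|_2+\sqrt n\,\|\Lambda\|)^2\le CL^2 ,
\]
and likewise for $G$. Thus $\EE\|F\|\,\|G\|\le C_1L^2$ for an absolute constant $C_1$. Since $\EE|\tau(\psi T\varphi)|\ge1/10$, there is an outcome for which
\[
|\tau(\psi T\varphi)|>\frac{\|F\|\,\|G\|}{20C_1L^2}.
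\]
For this outcome $F$ and $G$ are non-zero. Then $(\delta^5\varphi,\ \psi/(\|F\|\,\|G\|))$ is an $n$-pair of value at least $\kappa=\delta^5/(20C_1L^2)$.
\qed

\section{Operators with large trace}

In this section we prove Proposition~\ref{prop:inv}. Let $U$ and $V$ consist of the first $r$ columns of two independent Haar unitaries of order $n$. We use concentration of measure in the following form \cite[Theorem 5.17]{Me}. If a real function $f(U,V)$ is $1$-Lipschitz for the Hilbert--Schmidt metric, then
\begin{equation}\label{eq:conc}
{\mathbb P}(f>\EE f+t)\le e^{-nt^2/C}\qquad(t>0).
\end{equation}
The unit sphere of $\CC^r$ has a $1/4$-net of cardinality at most $9^{2r}$.

Put $u=Ue_1$ and $v=Ve_1$. For $\zeta\in\CC^n$, write $V^*\zeta=\langle\zeta,v\rangle e_1+\zeta'$. If $\zeta$ depends only on $u$ and $v$, then conditionally on these two vectors,
\begin{equation}\label{eq:rest}
\EE\|\zeta'\|^2\le(r/n)\|\zeta\|^2 .
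\end{equation}
The same is true with $U$ and $u$ in place of $V$ and $v$.

\subsection{The operator norm}

Let $\|S\|\le1$. For unit vectors $\xi,\eta\in\CC^r$, put
\[
f_{\xi,\eta}(U,V)=\sup_{\|a\|\le1}\big|\langle(S_{U,V}(a)-\tau(S)a)\xi,\eta\rangle\big| .
\]
This function is $4$-Lipschitz. By invariance, its mean does not depend on $\xi$ and $\eta$. We estimate the mean for $\xi=\eta=e_1$.

The functional $b\mapsto\langle S(b)v,u\rangle$ on $M_n$ has norm at most one. So it can be written as $b\mapsto\sum_ls_l\langle b\zeta_l,\chi_l\rangle$, where $s_l\ge0$, $\sum s_l\le1$, and $\zeta_l,\chi_l$ are unit vectors. These data depend only on $u$ and $v$. We have
\[
\langle S_{U,V}(a)e_1,e_1\rangle=\sum_ls_l\langle aV^*\zeta_l,U^*\chi_l\rangle .
\]
The components of $V^*\zeta_l$ and $U^*\chi_l$ along $e_1$ contribute $\langle S(uv^*)v,u\rangle\,a_{11}$ to this sum. Denoting the remaining components by $\zeta_l'$ and $\chi_l'$, we obtain
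\[
f_{e_1,e_1}\le|\langle S(uv^*)v,u\rangle-\tau(S)|+\sum_ls_l(\|\zeta_l'\|+\|\chi_l'\|).
\]
The Lipschitz function $\langle S(uv^*)v,u\rangle$ has mean $\tau(S)$, so by (\ref{eq:conc}) the first term has mean at most $C/\sqrt n$. By (\ref{eq:rest}), the second has mean at most $2\sqrt{r/n}$.

Now apply (\ref{eq:conc}) with $t$ a large multiple of $\sqrt{r/n}$. With positive probability, $f_{\xi,\eta}\le C\sqrt{r/n}$ for all $\xi,\eta$ in the net. Since $f_{\xi,\eta}$ is the norm of an expression which is sesquilinear in $(\xi,\eta)$, its supremum over the sphere is at most twice its maximum over the net. That supremum is $\|S_{U,V}-\tau(S)\id\|$.

\subsection{The completely bounded norm}

Let $\|S\|_{cb}\le1$, and write $S(b)=\sum a_lbb_l$ with $\sum a_la_l^*\le1$ and $\sum b_l^*b_l\le1$. Put $s_l=\tr(a_l)/n$ and $t_l=\tr(b_l)/n$. Then $\sum|s_l|^2\le1$, $\tau(S)=\sum s_lt_l$, and
\begin{equation}\label{eq:cb}
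S_{U,V}(a)-\tau(S)a=\sum_l(U^*a_lU-s_l)\,a\,V^*b_lV+\sum_ls_l\,a\,(V^*b_lV-t_l).
\end{equation}

Let $B$ be the column operator with entries $V^*b_lV-t_l$. The variable $\langle b_lv,v\rangle$ has mean $t_l$ and variance at most $\tr(b_l^*b_l)/n^2$. Together with (\ref{eq:rest}), this gives $\EE\|Be_1\|^2\le(r+1)/n$. By invariance the same bound holds for every unit vector $\xi$, and $\|B\xi\|$ is a $2$-Lipschitz function of $V$. So (\ref{eq:conc}) and the net show that $\|B\|\le C\sqrt{r/n}$ for some $V$.

In the same way, for some $U$ the row operator with entries $U^*a_lU-s_l$ has norm at most $C\sqrt{r/n}$. By (\ref{eq:cb}), $\|S_{U,V}-\tau(S)\id\|_{cb}\le C\sqrt{r/n}$. This completes the proof of Proposition~\ref{prop:inv}.
\qed

\section{Infinite sums of matrix algebras}

In this section we prove Proposition~\ref{prop:sum}. Let $\lambda=\|T\|$. In order to add up infinitely many maps $\varphi$, we must keep the sum of their weights bounded. The next lemma lets us cut down one map so as to leave room for the others.

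\begin{lem}\label{lem:cut}
For every $m$-pair $(\varphi,\psi)$ there is a positive functional $\omega$ on $A$, of norm at most one, with the following property. If $d\in A$, $0\le d\le1$, and $\varphi^d=(1-d)^{1/2}\varphi(\cdot)(1-d)^{1/2}$, then
\[
|\tau(\psi T\varphi)-\tau(\psi T\varphi^d)|\le2K\lambda\big(\omega(d)^{1/2}+m^{-1/2}\big).
\]
Moreover, $(\varphi^d,\psi)$ is an $m$-pair of weight at most $1-d$.
\end{lem}
\pf\
The last assertion is clear. For $y\in M_m(A)$, put
\[
f(y)=m^{-2}\sum_{p,q}(\psi Ty_{pq})_{pq}=m^{-1}\langle(\psi T)_m(y)\Omega,\Omega\rangle,
\]
where $\Omega=m^{-1/2}\sum e_p\otimes e_p$. By Lemma~\ref{lem:HP}(b), $|f(y)|\le K\lambda N(y)/m$. The Hahn--Banach theorem gives a decomposition $f=f_1+f_2$ with
\[
|f_1(y)|\le\frac{K\lambda}m\|y\|,\qquad|f_2(y)|\le\frac{K\lambda}m\max(\|y^t\|,\|y\|_{RC}).
\]
Write $f_1(y)=(K\lambda/m)\langle\pi(y)\xi,\eta\rangle$, where $\pi$ is a unital representation of the $m\times m$ matrices over the unitization of $A$, and $\|\xi\|,\|\eta\|\le1$. Define
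\[
\omega(d)=\tfrac12\big(\langle\pi(1_m\otimes d)\xi,\xi\rangle+\langle\pi(1_m\otimes d)\eta,\eta\rangle\big).
\]

Let $y=[\varphi(e_{pq})]$ and $b=1_m\otimes(1-d)^{1/2}$. We have to estimate $f(y-byb)$. Since $\varphi$ is a complete contraction,
\[
\|y\|\le m,\qquad\|y^t\|\le1,\qquad\|y\|_{RC}\le\sqrt m .
\]
The same bounds hold for $byb$. Thus $|f_2(y-byb)|\le2K\lambda m^{-1/2}$. Finally, $y-byb=(1-b)y+by(1-b)$ and $(1-b)^2\le1_m\otimes d$. Therefore
\[
|f_1(y-byb)|\le K\lambda\big(\|\pi(1-b)\eta\|+\|\pi(1-b)\xi\|\big)\le2K\lambda\,\omega(d)^{1/2}.\qed
\]

\begin{lem}\label{lem:hump}
Let $T$ and $\kappa$ be as in Proposition~\ref{prop:sum}, and let $(z_l)$ be a sequence in $B(H)$. Put $\epsilon_n=\kappa/(8n)$. There are $n$-pairs $(\varphi_n,\psi_n)$ and scalars $\tau_n$, for $n\ge1$, such that
\begin{description}
\item[(a)] $\sum_{l\le n}w(\varphi_l)\le1$.
\item[(b)] $\kappa/2\le|\tau_n|\le\lambda$ and $\|\psi_nT\varphi_n-\tau_n\id\|\le\epsilon_n$.
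\item[(c)] $\psi_nT\varphi_l=0$ and $\psi_n(z_l)=0$ for $l<n$.
\end{description}
\end{lem}
\pf\
For each $m$ in an infinite set $I_0\subset\NN$, fix an $m$-pair of value at least $\kappa$. Let $\omega_m$ be its functional from Lemma~\ref{lem:cut}. Put $\beta=(\kappa/(8K\lambda))^2$. Along with the pairs we construct infinite sets $I_0\supset I_1\supset\cdots$ such that
\begin{equation}\label{eq:small}
\omega_m(w(\varphi_n))\le2^{-n}\beta\qquad(m\in I_n).
\end{equation}

Suppose that the first $n-1$ steps have been carried out. Put $d=\sum_{l<n}w(\varphi_l)$, and let $E$ be the span of the vectors $z_l$ and the spaces $T\varphi_l(M_l)$ for $l<n$. Choose an integer $L\ge2^n/\beta$, and set
\[
s=Ln,\qquad r=s(1+\dim E).
\]

For $m\in I_{n-1}$ we have $\omega_m(d)\le\beta$. So if $m\in I_{n-1}$ is large, cutting the fixed $m$-pair by $d$ as in Lemma~\ref{lem:cut} leaves a pair of value at least $\kappa/2$. If $m$ is also large compared with $r$, then Proposition~\ref{prop:inv} lets us compress this to an $r$-pair $(\varphi,\psi)$ with
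\[
w(\varphi)\le1-d,\qquad\|\psi T\varphi-\tau_n\id\|\le\epsilon_n,\qquad\kappa/2\le|\tau_n|\le\lambda .
\]
Every further compression keeps these properties.

Take any isometry $V:\CC^s\to\CC^r$. The span of $\psi(E)V\CC^s$ has dimension at most $r-s$. Hence there is an isometry $U:\CC^s\to\CC^r$ with $U^*\psi(E)V=0$. Split $\CC^s$ into $L$ orthogonal copies of $\CC^n$, and restrict $U$ and $V$ to each copy. This gives $L$ compressions of $(\varphi,\psi)$, each of which satisfies (a), (b) and (c).

The weights of these $L$ pairs add up to at most $w(\varphi)\le1$. So for each $m\in I_{n-1}$, the functional $\omega_m$ is at most $1/L$ on one of the weights. The same choice works for all $m$ in an infinite set $I_n\subset I_{n-1}$. We take the corresponding pair as $(\varphi_n,\psi_n)$, and (\ref{eq:small}) holds.
\qed

\medskip

{\bf Proof of Proposition~\ref{prop:sum}.}
Apply Lemma~\ref{lem:hump}, with $z_l=0$ in case (a) and with $(z_l)$ dense in $T(A)$ in case (b). By part (a) of the lemma,
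\[
J_0\big((a_n)\big)=\sum_n\varphi_n(a_n)
\]
defines a complete contraction $J_0:\MM\to A$. Indeed, it is the product of a contractive row, the block diagonal operator formed from the $a_n$, and a contractive column. The sum converges weak$^*$ in case (a) and in norm in case (b).

For $I\subset\NN$, let $\MM_I$ consist of the elements of $\MM$ supported on $I$. If a bounded functional on $\MM$ is restricted to the spaces $\MM_I$ for pairwise disjoint sets $I$, the norms of the restrictions are summable. Since $\psi_nTJ_0$ has finite rank, every infinite set therefore has an infinite subset $I'$ such that $\psi_nTJ_0$ has norm at most $\epsilon_n$ on $\MM_{I'}$. By a diagonal choice we obtain an infinite set $I$ such that
\begin{equation}\label{eq:tail}
\big\|\psi_nTJ_0|_{\MM_{I\cap(n,\infty)}}\big\|\le\epsilon_n\qquad(n\in I).
\end{equation}

The formula $Q_0z=(\psi_n(z))_{n\in I}$ defines a complete contraction from $T(A)$ to $\MM_I$. In case (b) this uses part (c) of the lemma, which shows that $\psi_n\to0$ pointwise on $T(A)$. Let $D$ be the diagonal map $(a_n)\mapsto(\tau_na_n)$ on $\MM_I$, so that $\|D^{-1}\|_{cb}\le2/\kappa$.

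By (\ref{eq:tail}) and parts (b) and (c) of the lemma, the $n$th coordinate of $Q_0TJ_0-D$ has norm at most $2\epsilon_n$ on $\MM_I$. This coordinate takes values in $M_n$, so its completely bounded norm is at most $2n\epsilon_n=\kappa/4$. Hence $\|Q_0TJ_0-D\|_{cb}\le\kappa/4$, and $Q_0TJ_0$ has a completely bounded inverse on $\MM_I$.

Thus the identity of $\MM_I$ factors through $T$ by completely bounded maps. Since $I$ is infinite, $\MM$ is completely isometric to a corner of $\MM_I$, and the proposition follows.
\qed

\section{Subspaces of $M_N$}

{\bf Proof of Theorem~\ref{thm:4}.}
By Theorem~\ref{thm:1}, only the first assertion needs proof. We choose a basis of $X$ by maximizing a determinant, as in Lewis' change of density. For positive matrices $\mu,\nu\in M_N$ with $\tr\mu+\tr\nu=1$, consider the form
\[
(z,z')_{\mu,\nu}=\tr(\mu zz'^*)+\tr(z\nu z'^*)\qquad(z,z'\in X).
\]
Choose $(\mu,\nu)$ to maximize the determinant of this form with respect to a fixed basis of $X$. The maximum is positive. Let $z_1,\dots,z_d$ be an orthonormal basis for the resulting inner product.

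Differentiating the determinant along the segment toward any other admissible pair $(\mu',\nu')$ gives $\sum_l(z_l,z_l)_{\mu',\nu'}\le d$. This means that
\begin{equation}\label{eq:lewis}
\Big\|\sum_lz_lz_l^*\Big\|\le d,\qquad\Big\|\sum_lz_l^*z_l\Big\|\le d .
\end{equation}

The matrices $\sigma=(\mu+1/N)/2$ and $\omega=(\nu+1/N)/2$ have trace at most one. For $z\in X$,
\[
\|\sigma^{1/2}z\omega^{1/2}\|_2^2=\tr(\sigma z\omega z^*)\ge\frac1{4N}(z,z)_{\mu,\nu}.
\]
So every singular value of the map $e_l\mapsto\sigma^{1/2}z_l\omega^{1/2}$, from $\CC^d$ to $M_N$ with the Hilbert--Schmidt norm, is at least $1/(2\sqrt N)$. Its polar decomposition provides Hilbert--Schmidt orthonormal matrices $b_1,\dots,b_d$ with
\[
\sum_l\tr(b_l^*\sigma^{1/2}z_l\omega^{1/2})\ge\frac d{2\sqrt N}.
\]

Define $x\in M_N(X)$ by $x_{ij}=\sum_l\overline{(b_l)_{ij}}\,z_l$. The left side of the last inequality equals $\langle x\xi,\eta\rangle$, where $\xi=(\omega^{1/2}e_j)_j$ and $\eta=(\sigma^{1/2}e_i)_i$ have norm at most one. Hence $\|x\|^2\ge d^2/(4N)$. By orthonormality of the $b_l$ and (\ref{eq:lewis}), $\|x\|_{RC}^2\le d$. It follows that $\rho(X)\ge d/(4N)$.
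\qed

\medskip

We close with some examples and problems.

\begin{example}{\rm
The Cartan factor $M_{p,q}$ of $p\times q$ matrices has $\rho(M_{p,q})=\min(p,q)$, which is its rank as a Jordan triple. The lower bound comes from the matrix $[e_{ij}]$ of order $\min(p,q)$. The upper bound is Lemma~\ref{lem:elem}(b), applied to $x$ and to $x^*$. The spaces $M_{r,N}\subset M_N$, together with Theorem~\ref{thm:1}(c), show that the order $d/N$ in Theorem~\ref{thm:4} cannot be improved.}
\end{example}

\begin{example}{\rm
By Theorem~\ref{thm:1}(a) and (c), among ranges of projections of norm at most $\lambda$ the matrix rank is a Banach space invariant up to constants. More precisely,
\[
\rho(X)\le C'_\lambda\,d(X,Y)^2\rho(Y),
\]
where $d(X,Y)$ is the Banach--Mazur distance. Taking $Y$ to be a column Hilbert space, we see that the spin factors and the spaces $H_n^k$ of \cite{NR} have matrix rank bounded by an absolute constant.}
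\end{example}

\begin{example}{\rm
The projection cannot be dispensed with. Let $X$ be the closed span of the canonical unitaries $u_l$ in the full $C^*$-algebra of the free group on countably many generators. Let $b_1,\dots,b_{n^2}$ be an orthogonal basis of $M_n$ consisting of unitaries. Then $x=\sum b_l\otimes u_l$ has $\|x\|=n^2$ and $\|x\|_{RC}^2=n^3$, so $\rho(X)=\infty$. But $X$ is isometric to $\ell^1$, which has cotype 2 and so does not contain the spaces $M_r$ uniformly.}
\end{example}

\begin{prob}
Let $X$ be an injective operator space with $\rho(X)<\infty$. Is $X$ completely isomorphic to a subspace of an $\ell^\infty$-sum of row and column Hilbert spaces?
\end{prob}

We have not been able to decide this even when $X$ is isomorphic to $\ell^2$. In that case the question is the isomorphic form of Robertson's theorem \cite{Ro}, and it is part of Rosenthal's conjecture on the CSEP \cite{Ros}.

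\begin{prob}
Let $X$ be a complemented subspace of a $C^*$-algebra with $\rho(X)<\infty$. Does $X$ have local unconditional structure in the sense of {\rm \cite{GL}}?
\end{prob}

\end{document}
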